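\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Qd}{\mathrm{Qd}}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title[Rank two groups and products of two spheres]{Finite groups of rank two which act freely\\ on no product of two spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that a finite group which $p'$-involves $\Qd(p)$ can act freely on a finite complex homotopy equivalent to $S^n\times S^m$ only if $n$ and $m$ are bounded in terms of $p$. This determines the groups of rank two which have such actions in infinitely many dimensions. It also gives solvable groups and simple groups of rank two with no such action at all, so the rank conjecture of Benson and Carlson is false.
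\end{abstract}

\maketitle

\section{Introduction}

In this paper $p$ is an odd prime, and actions on complexes are cellular. The \emph{rank} of a finite group $G$ is the largest $k$ such that $G$ contains $(\bZ/q)^k$ for some prime $q$. Put
$$\Qd(p)=(\bZ/p)^2\rtimes SL(2,p),$$
with the natural action. The group $G$ \emph{involves} $\Qd(p)$ if $H/K\cong\Qd(p)$ for some $K\lhd H\le G$. It \emph{$p'$-involves} $\Qd(p)$ if $K$ can be chosen of order prime to $p$.

K{\i}zmaz and Yal\c c\i n \cite[Thm 1.1]{KY} proved that these two conditions agree for groups of $p$-rank two when $p>3$. For groups of $p$-rank two, $p'$-involvement is also equivalent to the absence of a mod-$p$ spherical fibration over $BG$ with a $p$-effective Euler class \cite[Thm 3.6]{KY}. This excludes one method of constructing free actions on products of two spheres. We show that the same condition excludes the actions themselves, outside a finite set of dimensions.

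\begin{theorem}\label{thm:bound}
For every odd prime $p$ there is a constant $N(p)$ with the following property. Let $G$ be a finite group which $p'$-involves $\Qd(p)$, or which involves $\Qd(p)$ with $p>3$. If $G$ acts freely on a finite complex $X\simeq S^n\times S^m$, then $n,m\le N(p)$.
\end{theorem}

Combined with the existence theorems of Adem--Smith \cite{AS} and Jackson \cite{Jackson}, this extends the equivalence of K{\i}zmaz and Yal\c c\i n to a statement about actions.

\begin{theorem}\label{thm:iff}
For a finite group $G$ of rank two the following are equivalent.
\begin{enumerate}
\item There is no odd prime $p$ for which $G$ $p'$-involves $\Qd(p)$.
\item $G$ does not $3'$-involve $\Qd(3)$, and involves no $\Qd(p)$ with $p>3$.
\item For infinitely many pairs $(n,m)$, the group $G$ acts freely on a finite complex homotopy equivalent to $S^n\times S^m$.
\end{enumerate}
\end{theorem}

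The question behind this line of work is the \emph{rank conjecture} of Benson and Carlson \cite{BC}. It predicts that a group of rank $k$ acts freely on a finite complex homotopy equivalent to a product of $k$ spheres. For $k=1$ this is a theorem of Swan \cite{Swan}. For $k=2$ it is proved in \cite{AS,Jackson} under condition (1). For $\Qd(p)$, \"Unl\"u \cite{Unlu} excluded actions on finite homotopy spheres with rank one isotropy. Okay and Yal\c c\i n \cite{OY} excluded spherical fibrations with $p$-effective Euler class, a result also announced by Adem and Grodal, and they excluded free actions with $n=m$. The problem for $\Qd(p)$ is listed as open in the recent survey \cite[Ex 6.8]{HY}. Theorem \ref{thm:bound} implies that the conjecture is false.

\begin{theorem}\label{thm:counter}
Each of the following groups has rank two, and acts freely on no finite complex homotopy equivalent to a product of two spheres.
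\begin{enumerate}
\item $\Qd(p)\times(\bZ/q\rtimes\bZ/l)$, where $l$ is a prime which is large in terms of $p$, $q\equiv1\pmod l$ is a prime, and $\bZ/l$ acts faithfully. For $p=3$ this group is solvable.
\item The simple group $PSL(3,q)$, for every sufficiently large prime $q\equiv 1\pmod 9$.
\end{enumerate}
\end{theorem}

The three theorems are proved in Section \ref{sect:proofs}. They rest on two estimates for a free action of $\Qd(p)$ with $n=2a-1\le m=2b-1$. In Sections \ref{sect:ideal} and \ref{sect:period} we show that $b$ is at least exponential in $a$. In Section \ref{sect:fixed} we show that $\log b$ is at most quadratic in $\log a$.

For the first estimate we attach to the action an ideal in Morava $E$-theory. It refines the Steenrod closed parameter ideals which were studied for $A_4$ in \cite{RSY,RS}. The model for the estimate is the classical fact that $(p^i,v_1^j)\subset BP_*$ is invariant only when $p^{i-1}$ divides $j$ (see \cite{MRW}). The second estimate is a quantitative version of the obstruction in \cite{Unlu,OY}, and the idea of replacing Smith theory by Lannes' $T$-functor is taken from \cite{OY}.

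\section{Free actions and Morava $E$-theory}\label{sect:ideal}

Constants, including those implied by $O(\cdot)$, depend only on $p$. Cohomology has coefficients in $\bF_p$ unless otherwise stated, and $Q_i$ denotes a Milnor primitive. We write $\Qd(p)=V\rtimes\Gamma$ with $\Gamma=SL(2,p)$. For $1\le n\le m$, a finite complex has \emph{type $(n,m)$} if its $\bZ_{(p)}$-cohomology ring is that of $S^n\times S^m$.

For $P\cong(\bZ/p)^2$ we have $H^*P=\bF_p[x,y]\otimes\Lambda(e_1,e_2)$, with $Q_0(e_1e_2)=xe_2-ye_1$. If $\alpha$ is zero or a nonconstant form in $x,y$, then $\bF_p[x,y]/(\alpha)$ has zero socle. Therefore
\begin{equation}\label{eq:poly}
\text{a class of even degree in $H^*P/(\alpha)$ killed by $Q_0$ is a polynomial in $x,y$.}
\end{equation}

\begin{lemma}\label{lem:shape}
Let $P\cong(\bZ/p)^2$ act freely on a complex $X$ of type $(n,m)$, and trivially on $H^*(X;\bZ_{(p)})$. Then $n=2a-1$, $m=2b-1$ and $H^*(X/P)=H^*P/(\alpha,\beta)$, where $\alpha,\beta$ are coprime forms in $x,y$ of degrees $a,b$. If $n<m$, then $\alpha$ is the transgression of a generator of $H^n(X)$.
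\end{lemma}

\begin{proof}
Suppose that $n=m$. Then $n$ is odd, since $p^2$ divides the Euler characteristic. The two transgressions $\alpha,\beta$ are polynomials by \eqref{eq:poly}. The page $E_{n+1}$ of the Serre spectral sequence is their Koszul complex. Its middle homology survives and so is finite. Hence $\alpha,\beta$ are coprime, and the result follows.

Suppose that $n<m$. Consider the truncations $C'=\tau_{\le n}C^*(X)$ and $C''=\tau_{\ge m}C^*(X)$ in the derived category of $\bF_pP$-modules. The $k$-invariant of $C'$ is the transgression $\alpha\in H^{n+1}P$. The cup product identifies $C''$ with a shifted dual of $C'$, so $C''\simeq C'[-m]$. By freeness, the connecting map $H^{i-m}(P;C')\to H^{i+1}(P;C')$ is bijective for large $i$. Thus the subspace $H^*P/(\alpha)$ of $H^*(P;C')$ has bounded dimension in each degree, and $\alpha$ is not nilpotent. It therefore has even degree. As it lifts to $\bZ_{(p)}$, it is a polynomial.

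Now $H^*(P;C')=H^*P/(\alpha)$, and the connecting map is multiplication by a non-nilpotent class $\beta$. This class also lifts to $\bZ_{(p)}$, so it is a polynomial. The cokernel is finite, so $\alpha$ and $\beta$ are coprime.
\end{proof}

The hypothesis on the action in cohomology is automatic if $n<m$. It also holds for $V$ whenever $\Qd(p)$ acts. Indeed, $V$ is the unique minimal normal subgroup, $\Qd(p)$ does not embed in $GL(2,p)$, and reduction mod $p$ is injective on finite subgroups of $GL(2,\bZ_{(p)})$.

Let $E$ be Morava $E$-theory of height two over $\overline\bF_p$, so that $E^0=W[[u]]$ with $W=W(\overline\bF_p)$. The stabilizer group $\bS=\cO^\times$ acts on $E$, where $\cO$ is the maximal order in the quaternion division algebra over $\mathbb Q_p$. Let $D$ be the ring classifying Drinfeld structures of level $p$ on the formal group of $E$. We use the following standard facts \cite{Drinfeld,GS}.
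\begin{itemize}
\item $D$ is an $\bS\times GL(2,p)$-equivariant quotient of $E^0(BP)$. It is a regular local ring of dimension two, finite and free over $W[[u]]$. Its maximal ideal $\fm$ is generated by the Euler classes $x,y$.
\item $D[1/p]$ is an \'etale Galois extension of $W[[u]][1/p]$ with group $GL(2,p)$.
\item The series $[p](T)$ is a unit multiple of $\prod_\chi(T-x_\chi)$, where $x_\chi$ runs over the Euler classes of the characters of $P$.
\end{itemize}
Let $\Lambda$ be a sum of $p+1$ nontrivial characters of $P$ with distinct kernels. By the last fact, its Euler class is a unit multiple of an element $\pi\in D$ with $\pi^{p-1}=p$. As $\Gamma$ is the commutator subgroup of $GL(2,p)$, we get
$$R:=D^\Gamma=W[\pi][[u]],$$
and $D$ is free over $R$.

We also use the Adams spectral sequence for the $p$-completed cohomology $BP\langle j\rangle^*(Y)$, where $j\ge2$ and $Y$ is bounded below and of finite type. Its $E_2$-term is the homology of $H^*(Y)[v_0,\dots,v_j]$ with differential $\sum v_iQ_i$. For $Y=BP$, the classifying space of $P$, this is a Koszul complex with homology
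$$\cR_j=\bF_p[v_0,\dots,v_j,x,y]/(r_x,r_y),\qquad r_x=\sum v_ix^{p^i},\quad r_y=\sum v_iy^{p^i}.$$
This lies in even degrees, so the spectral sequence collapses. The sequence $v_0,r_x,r_y$ is regular, and the Jacobian of $(r_x,r_y)$ in $x,y$ is $v_0^2$. Hence $\cR_j$ is a reduced complete intersection. From now on $BP$ always denotes the Brown--Peterson spectrum.

\begin{proposition}\label{pro:ideal}
Suppose that $\Qd(p)$ acts freely on a complex $X$ of type $(2a-1,2b-1)$. Then $D$ has an $\bS\times\Gamma$-stable ideal $J$, generated by two elements, with $\fm^{a+b}\subseteq J\subseteq\fm^a$.
\end{proposition}

\begin{proof}
Let $J$ be the image in $D$ of the kernel of $E^0(BV)\to E^0(X/V)$. It is stable by naturality. It is enough to find two generators whose initial forms are the $\alpha,\beta$ of Lemma \ref{lem:shape}.

Put $k=BP\langle2\rangle$, and let $Y$ be the cofibre of $X/V\to BV$. The reduced cohomology of $Y$ is the ideal $(\alpha,\beta)$, whose Koszul resolution commutes with the $Q_i$. So the Adams spectral sequence for $\tilde k^*(Y)$ has an exact sequence
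$$0\to E_2^{\rm odd}\to\cR_2\xrightarrow{(\beta,-\alpha)}\cR_2^{\,2}\to E_2^{\rm even}\to0.$$
The module $E_2^{\rm odd}$ is killed by a power of the minimal prime $(x,y)$ of the reduced ring $\cR_2$. It is therefore finitely generated over $\bF_p[v_0,v_1,v_2]$ and embeds in the localization $\bF_p(v_0,v_1,v_2)$.

If a nonzero differential hit the odd part, then $E_\infty^{\rm odd}$ would be a torsion module, and so $\tilde k^{\rm odd}(Y)$ would be a torsion $k^*$-module. But the top class of $X$ gives a non-torsion element of $k^{2a+2b-1}(EV,X)$, and transfer to $\tilde k^{\rm odd}(Y)$ followed by restriction multiplies it by $p^2$. Hence all even classes are permanent cycles.

It follows that the kernel of $k^*(BV)\to k^*(X/V)$ is generated by two lifts of $\alpha$ and $\beta$. Finally, $E^*$ is flat over $k^*$ and $E^*(X/V)=E^*\otimes_{k^*}k^*(X/V)$, so the same elements generate the kernel in $E$-theory. By homogeneity, their initial forms in $D$ are $\alpha$ and $\beta$.
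\end{proof}

\section{Invariant ideals and the period map}\label{sect:period}

Let $\ord$ be the valuation with $\ord p=1$. Put $K=W[\pi][1/p]$ and $\partial=d/du$. For a series $f=\sum a_nu^n$ over $K$ and $t>0$, put
$$\ord_tf=\inf_n\,(\ord a_n+nt),$$
and give the form $f\,du/u$ the same value. If $f$ is a power series over $W[1/p]$ and $k\in\bZ$, then checking each coefficient shows that
\begin{equation}\label{eq:round}
\ord_tf\ge k-1+\tfrac1{p-1}\quad\Longrightarrow\quad\ord_{(p-1)t}f\ge k.
\end{equation}
For irrational $s\in(0,1)$, let $\cE_s$ be the field of Laurent series over $W[1/p]$ with $\ord a_n+ns\to\infty$ as $|n|\to\infty$. The group $\bS$ acts on it by isometries. A nonzero $f\in\cE_s$ has a unique term of least valuation. Its exponent, the \emph{dominant exponent} of $f$, equals $\Res(df/f)$.

Let $\zeta\in\bZ_{p^2}\subset\cO$ be a root of unity of order $p^2-1$, and put $g=1+p\zeta$. Then $g$ fixes $\pi$, and $\zeta$ multiplies $\pi$ by a root of unity. We use the following results of Gross and Gross--Hopkins \cite{Gross}, \cite[\S\S23, 25]{GH}.
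\begin{itemize}
\item The coordinate $u$ can be chosen so that the stabilizer of the point $u=0$ is $\bZ_{p^2}^\times$, and $\zeta$ multiplies $u$ by a root of unity of order $p+1$.
\item The period map $w$ is an \'etale map from the open unit disc to $\mathbb P^1$, and $gw=\lambda w$ for a constant $\lambda$ with $\ord(\lambda-1)=1$.
\item The zeros and poles of $w$ are the zero $u=0$ and, for each $j\ge1$, the $d_j=p^j+p^{j-1}$ quasi-canonical liftings of level $j$. These satisfy $\ord u=1/d_j$.
\end{itemize}
Thus $\omega=dw/w$ is $g$-invariant, and $\omega=du/(u\rho)$, where $\rho$ is analytic on the open unit disc, $\rho(0)=1$, and $\rho$ has $d_j$ zeros of valuation $1/d_j$ and no others. Let $\mu$ be the number of $j$ with $d_js<1$. Then $p^{\mu+2}\ge1/s$, and the valuation and dominant exponent of $\rho$ in $\cE_s$ satisfy
\begin{equation}\label{eq:rho}
\ord_s\rho=\sum_{j\le\mu}(d_js-1)\le2-\mu,\qquad n_\rho=\frac{(p+1)(p^\mu-1)}{p-1}.
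\end{equation}
Since $gu/u\in1+(p,u)$, the operator $g-1$ has norm less than one on $\cE_s$. So $\xi=\log g$ is a continuous derivation. From $\xi w=(\log\lambda)w$ we get $\xi=(\log\lambda)u\rho\,\partial$.

\begin{lemma}\label{lem:residue}
Let $F\in\cE_s^\times$ have dominant exponent $n$. If $\ord_s(gF/F-1)\ge\gamma\ge\frac12$, then $\ord n\ge\gamma+\mu-3$.
\end{lemma}

\begin{proof}
Both $\omega$ and the residue are $g$-invariant. Hence
$$\Res\big(\log(g^kF/F)\,\omega\big)=k\Res\big(\log(gF/F)\,\omega\big)\qquad(k\geq 1).$$
Divide by $k=p^i$ and let $i\to\infty$. The left side tends to $\Res((\xi F/F)\omega)=n\log\lambda$. The right side has valuation at least $\gamma+\mu-2$ by \eqref{eq:rho}.
\end{proof}

In the next two lemmas $t>0$ is smaller than a suitable constant, and the given power series converge on the disc $\ord u>t$.

\begin{lemma}\label{lem:invariant}
There is a constant $\kappa$ with the following property. Let $f$ be a power series over $W[1/p]$ with $f(0)=0$. Suppose that either
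\begin{enumerate}
\item $\ord_t(gf-f)\ge0$, or
\item $f$ is a series in $u^{p+1}$, and $\eta=f\,du/u$ satisfies $\ord_t(g\eta-\eta)\ge0$.
\end{enumerate}
Then $\ord_{\kappa t}f\ge0$.
\end{lemma}

\begin{proof}
Put $\gamma(s)=-\ord_sf$. Let $s\in(t,1)$ be irrational with $\gamma=\gamma(s)\ge\frac12$, and let $n\ge1$ be the dominant exponent of $f$. In case (1), Lemma \ref{lem:residue} gives $n\ge p^{\gamma+\mu-3}$.

In case (2), apply that lemma to $F=\eta/\omega=f\rho$. We get $\ord(n+n_\rho)\ge\gamma+\mu-3$. By \eqref{eq:rho}, the integer $(p-1)n-(p+1)$ has valuation at least $\mu-3$. It is positive because $n\ge p+1$, so $n\ge p^{\mu-4}$. As $n_\rho\le2p^\mu$, we obtain $p^5n\ge n+n_\rho\ge p^{\gamma+\mu-3}$.

In both cases $n\ge p^{\gamma-10}/s$. The function $\gamma$ is piecewise linear with slope $-n$, so $\frac{d}{ds}p^{-\gamma}\ge p^{-10}/s$ as long as $\gamma\ge\frac12$. Integrating shows that $\gamma(s)<\frac12$ once $s/t$ exceeds a constant. Now apply \eqref{eq:round}.
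\end{proof}

Let $\cL_t$ be the set of series $\log c$ with $c\in1+uK[[u]]$ and $\ord_tc\ge0$. It is a $\bZ_{(p)}$-module, stable under $g$ and $\zeta$. It contains every $f\in uK[[u]]$ with $\ord_tf\ge\frac1{p-1}$.

\begin{lemma}\label{lem:exp}
There is a constant $\kappa$ such that if $h\in uK[[u]]$, and both $gh-h$ and $\zeta h-h$ lie in $\cL_t$, then $h\in\cL_{\kappa t}$.
\end{lemma}

\begin{proof}
Below, $t_1\le t_2\le t_3$ are suitable constant multiples of $t$. Averaging over $\langle\zeta\rangle$ changes $h$ by an element of $\cL_t$, so we may assume $\zeta h=h$.

Write $gh-h=\log c$. The coefficient of $u^n$ in $c$ is integral when $nt<\frac1{p-1}$. Hence there is $c_0\in1+uW[u]$ with $\ord_{2t}(c-c_0)\ge\frac1{p-1}$, and $z=\log(c/c_0)$ satisfies the same bound. Write $h=\sum_{i=0}^{p-2}\pi^ih_i$ and $z=\sum_{i=0}^{p-2}\pi^iz_i$, with $h_i,z_i$ series over $W[1/p]$. By \eqref{eq:round}, $\ord_{t_1}z_0\ge1$ and $\ord_{t_1}z_i\ge0$ for all $i$. For $i\ge1$ we have $gh_i-h_i=z_i$, so Lemma \ref{lem:invariant} gives $\pi^ih_i\in\cL_{t_2}$.

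It remains to treat $h_0$, which is a series in $u^{p+1}$ with $gh_0-h_0=\log c_0+z_0$. Applying Lemma \ref{lem:invariant}(2) to $dh_0$ gives $\ord_{t_2}(u\partial h_0)\ge0$. Let $\varphi$ act by the Frobenius $\mathrm{Fr}$ on $W$ and by $u\mapsto u^p$. The Dieudonn\'e--Dwork lemma says that a series $F$ over $W[1/p]$ with constant term $1$ is integral if and only if $(1-\varphi/p)\log F$ is integral. Put $H=(1-\varphi/p)h_0$. Then
$$gH-H=(1-\varphi/p)(\log c_0+z_0)+(\varphi g-g\varphi)h_0/p.$$
The first term has $\ord_{t_2}\ge0$. So does the second: we have $g\varphi(u)=\varphi g(u)e^{q}$ with $q\in pW[[u]]$, and Taylor's formula gives
$$(g\varphi-\varphi g)h_0=\sum_{k\ge1}\frac{q^k}{k!}\big((u\partial)^kh_0^{\mathrm{Fr}}\big)(\varphi g(u)).$$
Therefore $\ord_{t_3}H\ge0$ by Lemma \ref{lem:invariant}(1).

Split $H=H'+H''$, where $H'$ consists of the terms of degree less than $1/t_3$. Then $H'$ is integral, and $\ord_{2t_3}(\varphi^kH''/p^k)\ge2p^k-1-k\ge1$ for all $k\geq0$. In the expansion $h_0=\sum_{k\ge0}\varphi^kH/p^k$, the part coming from $H'$ is the logarithm of an integral series, by the Dieudonn\'e--Dwork lemma. The part coming from $H''$ lies in $\cL_{2t_3}$. Hence $h_0\in\cL_{2t_3}$.
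\end{proof}

The derivation $\partial$ extends to $D[1/p]$ and commutes with $\Gamma$. By \'etaleness there is a constant $e_0$ such that $p^{e_0}\partial D\subseteq D$ and $p^{e_0}df=(p^{e_0}\partial f)\,du$ for all $f\in D$, in the module of continuous differentials over $W$.

\begin{lemma}\label{lem:derivation}
If $J\subseteq D$ is an $\bS$-stable ideal containing $\fm^N$, where $N\ge2$, then $p^e\partial J\subseteq J$ for some $e=O(\log N)$.
\end{lemma}

\begin{proof}
Choose a constant $k\geq1$ such that $1+p^k\cO$ acts trivially on $D/\fm^2$, and put $d=\lceil\log_pN\rceil$. For $\sigma\in1+p^k\cO$, the operator $\sigma-1$ raises the $\fm$-adic filtration. Consider the operator
$$\theta_\sigma=\sum_{0<i<N}(-1)^{i-1}\frac{p^d}{i}(\sigma-1)^i$$
on $D/J$. It is a derivation, by the identity $\log((1+X)(1+Y))=\log(1+X)+\log(1+Y)$ modulo terms of degree $N$. Similarly $\sigma^{p^{d+1}}=\sum_{i<N}(p^i/i!)\theta_\sigma^i$.

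Let $\mathfrak a\subseteq D/J$ be the ideal generated by the images of all the $\theta_\sigma$. The formula $p^{e_0}\theta_\sigma(f)=(p^{e_0}\partial f)\theta_\sigma(u)$ shows that $\mathfrak a$ kills the image of $p^{2e_0}\partial J$ in $D/J$.

On the other hand, $1+p^j\cO$ acts trivially on $(D/J)/\mathfrak a$, where $j=k+d+1$. So every element of $p^j\cO$ lifts, uniquely, to an endomorphism of the universal deformation over this ring. Commutators act as zero on its tangent space. If $\Pi\in\cO$ is the standard uniformizer, the square of $\Pi\zeta-\zeta\Pi$ lies in $p\bZ_p^\times$. Hence $p^{4j+1}\in\mathfrak a$, and the lemma follows.
\end{proof}

We need the bound of Dwork and Robba \cite{DR} in the following form (see also \cite[Ch 18]{Kedlaya}). Let $s>0$, and let $\Theta$ be a $2\times2$ matrix of analytic functions on the disc $\ord u\ge s$, with $\ord_s\Theta\ge-e$ and $e\geq0$. Suppose that the solution $U=\sum U_nu^n$ of $\partial U=U\Theta$ with $U_0=1$, and its inverse, converge for $\ord u>s$. Then
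\begin{equation}\label{eq:DR}
\ord U_n+ns\ge-e-1-\log_pn\qquad(n\ge1).
\end{equation}

\begin{proposition}\label{pro:lower}
Let $J=(f_1,f_2)$ be an $\bS\times\Gamma$-stable ideal of $D$ with $\fm^N\subseteq J\subseteq\fm^a$, where $a\geq1$ and $N\ge2$. Then $a=O(\log N)$.
\end{proposition}

\begin{proof}
Put $\delta=1+\log_pN$, and regard $f=(f_1,f_2)$ as a row vector. Extend $\ord_t$ to $K[[u]]\otimes_RD$ by taking the minimum over the coordinates in an $R$-basis of $D$. The function $\phi(t)=\ord_tf$ is nonnegative, nondecreasing and concave. We have $u^N\in J$, and $\fm^{C_0}\subseteq(p,u)D$ for a constant $C_0$. Hence
\begin{equation}\label{eq:phi}
(a/C_0-1)\,t\le\phi(t)\le Nt\qquad(0<t\le1).
\end{equation}
Consider the values $t=1/((p-1)M)$, where $M$ is a power of $2$ larger than a suitable constant. We claim that there are constants $C_1$ and $\kappa\geq1$ such that
\begin{equation}\label{eq:claim}
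\phi(t)\ge C_1\delta\quad\Longrightarrow\quad\phi(\kappa t)\ge\phi(1)-O(\delta).
\end{equation}
Assume this, and suppose that $a/\delta$ exceeds a sufficiently large constant. By \eqref{eq:phi}, the largest of these values of $t$ satisfies $\phi(t)\ge C_1\delta$. Concavity gives $\phi(t/2)\ge\phi(\kappa t)/2\kappa$, so by \eqref{eq:claim} this inequality passes from $t$ to $t/2$. It then holds for arbitrarily small $t$, which contradicts \eqref{eq:phi}.

It remains to prove \eqref{eq:claim}. Its hypothesis gives $t\ge1/N$. Let $A$ be the ring of power series over $K$ with $\ord_t\ge0$, and let $B=A\otimes_RD$. We write $\approx$ for equality up to a term with $\ord_t\ge\phi(t)-O(\delta)$. The implied constants will not depend on $C_1$, which is chosen last.

\emph{Step 1: the structure matrices.} For $\sigma\in\langle g,\zeta\rangle\times\Gamma$, choose $\Psi_\sigma\in GL_2(D)$ with $\sigma f=f\Psi_\sigma$. By Lemma \ref{lem:derivation}, $\partial f=f\Theta$ for some $\Theta\in p^{-e}M_2(D)$ with $e=O(\delta)$. Since $f_1,f_2$ is a regular sequence, every relation between them has coefficients in $J$. Computing $\sigma\tau f$ and $\partial\sigma f$ in two ways gives
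\begin{equation}\label{eq:cocycle}
\Psi_{\sigma\tau}\approx\Psi_\sigma\,\sigma(\Psi_\tau),\qquad
\partial(\sigma u)\,\sigma(\Theta)\approx\Psi_\sigma^{-1}\Theta\Psi_\sigma+\Psi_\sigma^{-1}\partial\Psi_\sigma .
\end{equation}

\emph{Step 2: descent to the disc.} We find $T\in GL_2(B[1/p])$ such that $\ord_tT^{\pm1}\ge-O(1)$, the entries of $fT$ lie in $A[1/p]$, and $\Psi_\sigma\sigma(T)\approx T$ for $\sigma\in\Gamma$.

The functor $H^2(\Gamma;-)$ is killed by $p$. So a map $\Gamma\to GL_2(B)$ which is a cocycle modulo $p^k$, with $k\ge3$, can be changed by a multiple of $p^{k-1}$ into a cocycle modulo $p^{2k-2}$. As $B$ is $p$-adically complete, there is a true cocycle $\Psi'\approx\Psi$ on $\Gamma$. The matrix $T_1=|\Gamma|^{-1}\sum_\sigma\Psi_\sigma\Psi_\sigma'^{-1}$ satisfies $T_1\approx1$ and $\sigma(fT_1)=fT_1\Psi'_\sigma$.

Adjoin $\varpi=\pi^{1/M}$ to $K$. The analogue of $A$ over this field is the regular local ring $A'=W[\varpi][[u/\varpi]]$ of dimension two. Let $\Gamma$ act on the module of columns $F=(A'\otimes_RD)^2$ by $z\mapsto\Psi'_\sigma\sigma(z)$. The module $F^\Gamma$ is the kernel of a map of finite free $A'$-modules, so it is free. It has rank two by Galois descent.

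There are $x_i,y_i\in D$ and a constant $e_1$ such that $\sum_ix_i\sigma(y_i)$ equals $p^{e_1}$ for $\sigma=1$ and vanishes for the other $\sigma\in\Gamma$. Thus $p^{e_1}z=\sum x_i\operatorname{Tr}(y_iz)$ for $z\in F$, and $p^{e_1}F\subseteq D\cdot F^\Gamma$. The Galois group of $K(\varpi)/K$ is cyclic of order prime to $p$ and acts trivially on the residue field of $A'$. So $F^\Gamma$ has a basis of eigenvectors for this group. Multiplying each of them by some $\varpi^i$ with $0\le i<M$ makes it a column over $B$. If $T_2$ is the matrix of these two columns, then $T=T_1T_2$ has the required properties.

Now replace $f$, $\Psi_\sigma$, $\Theta$ by $fT$, $T^{-1}\Psi_\sigma\sigma(T)$, $T^{-1}\Theta T+T^{-1}\partial T$. The relations \eqref{eq:cocycle} persist, and $\ord_sf=\phi(s)+O(1)$ for all $s\ge t$. Moreover $\Psi_\sigma\approx1$ for $\sigma\in\Gamma$. So \eqref{eq:cocycle} shows that $\Theta$, $\Psi_g$ and $\Psi_\zeta$ are $\Gamma$-invariant up to $\approx$. Replace these three matrices by their averages over $\Gamma$. They now have entries in $A[1/p]$, the last two are invertible, and $\partial f=f\Theta$ still holds exactly.

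\emph{Step 3: the determinant.} Define $h$ by $\partial h=\operatorname{tr}\Theta$ and $h(0)=0$. For $\sigma\in\{g,\zeta\}$, let $c_\sigma$ be $\det\Psi_\sigma$ divided by its constant term. It has no zeros on the disc $\ord u>t$, so $\log c_\sigma\in\cL_t$. Taking traces in \eqref{eq:cocycle} gives
$$\partial(\sigma h-h-\log c_\sigma)\approx0.$$
Since $t\ge1/N$, we have $nt-\log_pn\ge-O(\delta)$ for all $n\ge1$. Integrating, and choosing $C_1$ large, we get $\ord_{2t}(\sigma h-h-\log c_\sigma)\ge1$. By Lemma \ref{lem:exp}, $e^h$ and $e^{-h}$ converge on the disc $\ord u>s$, where $s>t$ is a constant multiple of $t$.

\emph{Step 4: a second solution.} The entries of $f$ generate the unit ideal of $A[1/p]$, because $J$ contains a power of $p$. So on the disc $\ord u>s$ there is a row $z$ with $\det(f,z)=e^h$. Differentiating gives $\det(f,\partial z-z\Theta)=0$. Hence $\partial z-z\Theta=\psi f$ for an analytic function $\psi$. The rows $f$ and $z-(\int\psi)f$ form a fundamental system of solutions on this disc.

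Thus \eqref{eq:DR} applies, and gives $\ord_{2s}U\ge-O(\delta)$. Since $f=f(0)U$ and $\ord f(0)\ge\phi(1)-O(1)$, we conclude that $\phi(2s)\ge\phi(1)-O(\delta)$. This proves \eqref{eq:claim}.
\end{proof}

The next section needs a simpler statement about principal ideals which are nearly invariant. We put $\fm^j=D$ for $j\le0$.

\begin{proposition}\label{pro:principal}
Let $r,c\ge1$. Let $f\in\fm^r$ have an initial form of degree $r$ which is divisible by no linear form over $\bF_p$. Suppose that
$$\sigma f\in fD+\fm^{r+c}+\pi^c\,\fm^{r-(p+1)c}\qquad\text{for all }\sigma\in\bS.$$
Then $c=O(1+\ord r)$.
\end{proposition}

\begin{proof}
Consider a point of $D$ with $\ord u=t\in[\frac13,\frac12]$. The Newton polygon of $[p](T)$ has vertices $(1,1)$, $(p,t)$, $(p^2,0)$. So, after a change of basis in $GL(2,p)$,
$$\ord x=\frac t{p^2-p}<\ord y=\frac{1-t}{p-1},\qquad\ord\pi=p\ord x+\ord y.$$
At this point $\ord f=r\ord x$. The elements of $\fm^{r+c}+\pi^c\fm^{r-(p+1)c}$ have valuation at least $\ord f+c'$, where $c'=c/3p^2$.

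Let $F\in W[[u]]$ be the norm of $f$, and fix an irrational $s\in(\frac13,\frac12)$. By the above, $F$ has dominant exponent $(p^2-1)r$ in $\cE_s$, and
$$\sigma F/F\in W[[u]]+\{z\in\cE_s:\ord_sz\ge c'\}\qquad(\sigma\in\bS).$$
Let $\epsilon>0$ be a constant by which $g-1$ raises $\ord_s$. The polar part of $((g-1)^kF)/F$ then has $\ord_s\ge\max(c',k\epsilon)$. Summing the logarithmic series, we see that the polar part of $\xi F/F$ has $\ord_s\ge c'/2-O(1)$.

The same holds for $\xi'=\sigma\xi\sigma^{-1}$, where $\sigma\in\bS$ is a fixed element outside $\bZ_{p^2}^\times$. On the disc $\ord u\ge s$, the only zero of $\xi$ is $u=0$, and $\xi'$ does not vanish there. So $\partial$ is a fixed combination of $\xi$ and $\xi'$ with coefficients analytic on this disc. It follows that $(p^2-1)r=\Res(dF/F)$ has valuation at least $c'/2-O(1)$.
\end{proof}

\section{Approximate fixed points and Lannes' $T$-functor}\label{sect:fixed}

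In this section $\Qd(p)$ acts freely on a complex $X$ of type $(2a-1,2b-1)$ with $a<b$. Let $S$ be a Sylow $p$-subgroup, $Z$ its centre, and $\bar S=S/Z\cong(\bZ/p)^2$. The group $S$ has exponent $p$. So the preimage in $S$ of a subgroup $C\le\bar S$ of order $p$ is a group $P\cong Z\times C$.

When $b$ is large, $X$ resembles a sphere. We first construct a substitute for the suspended $Z$-fixed points of this sphere. For a spectrum $Y$ with a $C$-action we write $H_C^*(Y)=H^*(Y_{hC})$.

\begin{lemma}\label{lem:tower}
Suppose that $2b\ge p^{\ell+1}(2a+1)$, where $\ell\ge1$. Then $r=a/(p+1)$ is an integer, and there are maps of spectra with $\bar S$-action
$$S^1\to Y_\ell\to\dots\to Y_1\to Y_0,$$
where the action on $S^1$ is trivial, with the following properties for $C\le\bar S$ of order $1$ or $p$.
\begin{enumerate}
\item The images of $H_C^*(Y_{j-1})\to H_C^*(Y_j)$, for $1\le j\le\ell$, map isomorphically to one another. Denote them by $M_C$.
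\item $M_C$ is free over $H^*C$ on one generator of degree $2r+1$, and this generator restricts to a generator of $M_1$.
\item If $|C|=p$, this generator has nonzero image in $H_C^{2r+1}(S^1)=H^{2r}C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=2a+1$ and $\nu=p^{\ell+1}d$. We refer to \cite{Schwartz} for unstable modules and algebras.

\emph{Step 1: truncated resolutions.} Call an augmented simplicial unstable algebra $F_\bullet\to H^*(S^d)$ a \emph{$\nu$-resolution} if it is a resolution in internal degrees at most $\nu$, and each $F_s$ is free on generators with degrees in $[1,\nu]$. We claim that then, in all internal degrees,
\begin{equation}\label{eq:exact}
\pi_0F_\bullet=H^*(S^d),\qquad\pi_sF_\bullet=0\quad(0<s\le\ell).
\end{equation}
Let $\mathbb G$ be the comonad which takes a connected unstable algebra to the free one on its part in degrees $[1,\nu]$. In the bisimplicial object $\mathbb G^{\bullet+1}F_\bullet$, each $\mathbb G^{\bullet+1}F_s\to F_s$ is a resolution by freeness. Each $\mathbb G^{i+1}F_\bullet\to\mathbb G^{i+1}H^*(S^d)$ is a resolution too, since it is obtained from a simplicial homotopy equivalence of vector spaces by applying a functor. So $\pi_*F_\bullet$ does not depend on the $\nu$-resolution, and it suffices to check one example.

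The functor $\Omega$ on unstable modules preserves projectives and has one higher derived functor $\Omega_1$. This gives exact sequences
$$\Ext^s(\Omega M,M')\to\Ext^s(M,\Sigma M')\to\Ext^{s-1}(\Omega_1M,M').$$
For $i\geq1$ we have $\Omega\Sigma^i\bF_p=\Sigma^{i-1}\bF_p$ and $\Omega_1\Sigma^i\bF_p=\Sigma^{i'}\bF_p$ with $i'\le pi-1$. Also $\bF_p$ is projective. Induction on $k$ gives $\Ext^s(\Sigma^i\bF_p,\Sigma^k\bF_p)=0$ for $k>p^si$. Hence the minimal free resolution of $\Sigma^d\bF_p$ has all its generators in degrees at most $\nu$, up to homological degree $\ell+1$.

Make this resolution simplicial, and apply the Steenrod--Epstein enveloping algebra functor. This functor has a natural filtration whose quotients depend only on the underlying graded vector space. So the result is a resolution of $H^*(S^d)$. Omitting the generators of degree greater than $\nu$ gives a $\nu$-resolution which satisfies \eqref{eq:exact}.

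\emph{Step 2: a cosimplicial $S$-space.} Let $X'=X*S^1$, with trivial action and base point on $S^1$. In degrees at most $\nu$ it has the cohomology of $S^d$, and $H_S^*(X')$ agrees with a free $H^*S$-module on generators of degrees $0$ and $d$.

We use a truncated form of the Bousfield--Kan resolution \cite{BK}. For a connected simplicial set $Y$ over $BS$, let $A(Y)$ be the $\nu$-truncation of the simplicial affine $\bF_p$-space spanned by $Y$. It is a product of the Eilenberg--Mac Lane spaces $K(H_iY,i)$ for $1\le i\le\nu$. The functor $Y\mapsto BS\times A(Y)$ is a monad. Its unit induces a naturally split surjection on cohomology in degrees at most $\nu$, so its cosimplicial resolution is exact on cohomology in these degrees.

Apply this resolution to $X'_{hS}$, and pull back to $ES$. We obtain a cosimplicial $S$-space $X^\bullet$ under $ES\times X'$. Here $X^s=ES\times A^s$, where $A^s$ is a finite product of spaces $K(\bF_p,i)$ with $1\le i\le\nu$ and has trivial action. The free $H^*S$-modules $H_S^*(X^\bullet)$ resolve $H_S^*(X')$ in degrees at most $\nu$. Tensoring with $\bF_p$ over $H^*S$ shows that $H^*(X^\bullet)$ is a $\nu$-resolution.

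Let $P\le S$ have order $p^2$, and use reduced cohomology from now on. The complex $H_P^*(X^\bullet)$ consists of free $H^*P$-modules. By \eqref{eq:exact} and the graded Nakayama lemma, it is exact for $0<s\le\ell$, and its $\pi_0$ is free on one generator of degree $d$. This generator restricts to $\alpha_P\otimes[S^1]$ on $S^1$, where $\alpha_P$ is the nonzero form given by Lemma \ref{lem:shape}. So $\pi_0\cong\Sigma(\alpha_PH^*P)$, and the ideal $(\alpha_P)$ is closed under the Steenrod operations.

By Serre's theorem \cite{Serre}, $\alpha_P$ is a product of linear forms. It is thus the Euler class of a complex representation $U_P$ with $U_P^P=0$, and $\pi_0\cong H_P^*(S^{U_P\oplus\mathbb R})$ compatibly with restriction to $S^1$. The form $\alpha_V$ is $\Gamma$-invariant up to scalars, so $\dim U_V^Z=a/(p+1)=r$.

\emph{Step 3: fixed points.} Put $Y^s=\Map(ES,X^s)^Z$. This is a cosimplicial $\bar S$-space under $S^1$. Let $T$ be the component of Lannes' functor $T_Z$ at the inclusion $Z\le P$. By \cite{Lannes}, $T$ is exact on unstable $H^*P$-modules, it takes the Borel cohomology of a finite $P$-complex to that of its $Z$-fixed points, and it computes the cohomology of mapping spaces into products of Eilenberg--Mac Lane spaces. Thus, with $C=P/Z$,
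$$TH_P^*(X^s)\cong H_P^*(Y^s)\cong H^*Z\otimes H_C^*(Y^s),$$
naturally in $s$. It follows that $H_C^*(Y^\bullet)$ is exact for $0<s\le\ell$, and that its $\pi_0$ is
$$M_C=H_C^*(S^{U_P^Z\oplus\mathbb R}),$$
compatibly with restriction to $S^1$. Since $U_P^P=0$, this restriction is injective.

The space $(Y^s)_{hC}$ is equivalent over $BC$ to $BC\times\Map(BZ,A^s)$. So $H_C^*(Y^s)$ is free over $H^*C$, with quotient $H^*(Y^s)$. As $M_C$ is also free, $H^*(Y^\bullet)$ is exact in the same range, with $\pi_0$ equal to $M_1=\bF_p\otimes_{H^*C}M_C$. In particular $\dim U_P^Z$ does not depend on $P$, so it equals $r$.

\emph{Step 4: the tower.} Put $Y_j=\operatorname{Tot}_j\Sigma^\infty Y^\bullet$. This is a finite homotopy limit, so it commutes with homotopy orbits. The spectral sequence of the tower in $H_C^*$ has $E_2$-term $M_C$ in column $0$ and zero in columns $1,\dots,\ell$. Hence, for $1\le j\le\ell$, the module $M_C$ injects into $H_C^*(Y_j)$ and is the whole image of $H_C^*(Y_{j-1})$.
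\end{proof}

\begin{proposition}\label{pro:upper}
We have $\log b=O((1+\log a)^2)$.
\end{proposition}

\begin{proof}
Let $c\ge1$. We show that a tower as in Lemma \ref{lem:tower}, of a suitable length $\ell=O(c^2)$, produces an element $f$ satisfying the hypotheses of Proposition \ref{pro:principal}. That proposition excludes this for some $c=O(1+\log a)$. For the corresponding $\ell$ we must then have $2b<p^{\ell+1}(2a+1)$, as required.

Let $\Lambda$ be the representation of $\bar S$ defined in Section \ref{sect:ideal}, and let $L$ be its Euler class. Let $B_N$ be the unit sphere of $N\Lambda$, and put
$$H_N=H_{\bar S}^*(B_N)=H^*\bar S/(L^N),\qquad T(N,j)=(B_{N+}\wedge Y_j)_{h\bar S}.$$
We start with $N=6c$ and $j=1$. Classes are pulled back without change of notation when $j$ increases or $N$ decreases.

\emph{Step 1: a Thom class.} Adding one character at a time filters $B_N$ by subspaces $B^i$, for $0\le i<2(p+1)N$. The space $B^i$ is obtained from $B^{i-1}$ by attaching $\bar S\times_CD^i$, where $|C|=p$ and $D^i$ is a linear $C$-disc of dimension $i$. Each $B^i$ is a linear sphere $S(\Lambda')$ or a join $S(\Lambda')*\bar S/C$, where the Euler class of $\Lambda'$ is not a zero divisor. So $H^*\bar S\to H_{\bar S}^*(B^i)$ is onto. By the Thom isomorphism,
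\begin{equation}\label{eq:layer}
H_{\bar S}^*(B^i/B^{i-1}\wedge Y_j)\cong H_C^{*-i}(Y_j).
\end{equation}

Take the generator of $M_C$ over $B^0=\bar S/C$. It extends over $B^1$, because $\bar S$ acts trivially on the one-dimensional space $M_C^{2r+1}$. For $i\ge2$, the obstruction to extending it over $B^i$ lies in $H_C^{2r+2-i}(Y_j)$, and so vanishes when $j$ increases by one. Thus for some $j=O(c)$ we obtain $U\in H^{2r+1}T(N,j)$ which restricts to a generator of $M_1$ at every point of the connected space $B_N$. After one more increase of $j$, it restricts to a generator of $M_C$ at every point fixed by $C$.

We claim that every class in $H^*T(N,j)$ lies in $H_NU$ after $j$ increases by $2(p+1)N$. Indeed, suppose that a class vanishes over $B^{i-1}$. By \eqref{eq:layer}, after one increase of $j$ it is a multiple of $U$ over $B^i$. The coefficient lifts to $H^*\bar S$, so we can subtract this multiple and continue. The same argument applies to every smaller positive $N$.

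Let $\bar f\in H_N^{2r}$ be the pullback of $U$ along $S^1\to Y_j$. By Lemma \ref{lem:tower}(3), it is nonzero on every subgroup $C$ of order $p$. So $\bar f$ is not a zero divisor in $H_N$, and $H_NU$ is free of rank one. After increasing $j$ we have $Q_iU=\epsilon_iU$ for all $i$, and therefore $Q_i\bar f=\epsilon_i\bar f$. Restricting to the subgroups $C$ shows that the class $\epsilon_0\in H^1\bar S$ is zero. By \eqref{eq:poly}, $\bar f$ is a polynomial. Hence $Q_i\bar f=0$, so $\epsilon_i=0$ and $Q_iU=0$ for all $i$.

\emph{Step 2: the Adams spectral sequence.} Let $k$ be $BP$ or $BP\wedge BP$, completed at $p$. Let $k_i$ be the quotient of $k$ formed by the layers $0,\dots,i-1$ of its canonical Adams tower. It is a $k$-module, natural in $k$. The $E_2$-term for $BP$ is the inverse limit of those described in Section \ref{sect:ideal}; this limit is exact, since the groups are finite in each bidegree. For $BP\wedge BP$ one adjoins the polynomial generators $t_1,t_2,\dots$. In both cases the $E_2$-term $\cR$ for $B\bar S$ is reduced and even.

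The $E_2$-term for the module $H_N$ has even part $\cR/(L^N)$ and odd part $\operatorname{Ann}_\cR(L^N)$. The map $H_N\to H_{N-1}$ multiplies the odd part by $L$, and so kills it. Call a \emph{move} the operation of decreasing $N$ by one and increasing $j$ by $12(p+1)c$. By Step 1,
\begin{equation}\label{eq:move}
\text{a move takes the whole $E_2$-term for $k^*T(N,j)$ into $\cR\cdot U$.}
\end{equation}
In particular, a move kills all $E_2$-classes of even total degree.

The obstruction to lifting $U$ through one more layer of the tower for $BP$ is an $E_2$-class of total degree $2r+2$. So after $c$ moves, $U$ lifts to a class $\tilde U\in(BP_{c+2})^{2r+1}T(N,j)$.

Now let $k=BP\wedge BP$, with unit maps $\eta_L,\eta_R\colon BP\to k$. Suppose that $q\in k^0(B\bar S)$ and that $\eta_R\tilde U-q\,\eta_L\tilde U$ has filtration $i\le c$. Its leading term is a $d_1$-cycle, so by \eqref{eq:move} it lies in $\cR U$ after one move. We can then correct $q$ so as to raise the filtration. After $c+1$ moves we have
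$$\eta_R\tilde U=q\,\eta_L\tilde U\quad\text{in }(k_{c+1})^{2r+1}T(N,j).$$

\emph{Step 3: the Euler class.} Pull $\tilde U$ back along $S^1\to Y_j$ to a class of degree $2r$ on $(B_N)_{h\bar S}$. Apply the same successive approximation to this space, with $1$ in place of $U$. After $N$ decreases by a further $c+1$, the class agrees in $BP_{c+1}$-cohomology with the image of some $f\in BP^{2r}(B\bar S)$. We still have $N\ge c$. Therefore $\eta_Rf-q\,\eta_Lf$ vanishes in the $k_{c+1}$-cohomology of $(B_c)_{h\bar S}$.

By the Gysin sequence, this difference is a multiple of the Euler class $e(\Lambda)^c$ in $(k_{c+1})^*(B\bar S)$. The spectral sequence for $B\bar S$ collapses, so the cofactor agrees in $k_c$-cohomology with a class from $k^*(B\bar S)$. Hence
$$\eta_Rf=q\,\eta_Lf+e(\Lambda)^cz+z'\quad\text{in }k^{2r}(B\bar S),$$
where $z$ has degree $2r-2(p+1)c$ and $z'$ has Adams filtration at least $c$.

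Let $\iota\colon BP\to E$ be the orientation. For $\sigma\in\bS$, apply the ring map $k\to E$ given by $\iota$ and $\sigma\iota$, move to degree zero by periodicity, and pass to $D$. A class of degree $2i$ maps into $\fm^i$. The class $z'$ maps into $\fm^{r+c}$, since $p\in\fm$ and each $v_i$ with $i\ge1$ has negative degree. So
$$\sigma f\in fD+\pi^c\fm^{r-(p+1)c}+\fm^{r+c}.$$
The initial form of $f$ is congruent to $\bar f$ modulo $L$, so it is divisible by no linear form over $\bF_p$. These are the hypotheses of Proposition \ref{pro:principal}.
\end{proof}

\section{The proofs of Theorems \ref{thm:bound}, \ref{thm:iff} and \ref{thm:counter}}\label{sect:proofs}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
By Heller's theorem \cite{Heller}, $G$ has rank at most two. So by \cite[Thm 1.1]{KY} we have, in either case, subgroups $K\lhd H\le G$ with $H/K\cong\Qd(p)$ and $|K|$ prime to $p$. The group $\Qd(p)$ acts freely on $X/K$.

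Assume $n\le m$. By Smith theory, $(\bZ/p)^2$ cannot act freely on a finite complex with the mod-$p$ homology of a sphere or a point. This excludes $n=0$. The Euler characteristic shows that $n$ and $m$ are not both even. If $K$ acted nontrivially on $H^*(X;\bZ_{(p)})$, the invariants would then have total rank at most two, which Smith theory again excludes. Hence $X/K$ has type $(n,m)$.

By Lemma \ref{lem:shape}, $n=2a-1$ and $m=2b-1$. Propositions \ref{pro:ideal} and \ref{pro:lower} give $a=O(\log 2b)$. If $a=b$, this bounds both numbers. If $a<b$, Proposition \ref{pro:upper} gives $a=O((1+\log a)^2)$. So $a$ is bounded, and by the same proposition $b$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
The equivalence of (1) and (2) is \cite[Thm 1.1]{KY}, and (3) implies (1) by Theorem \ref{thm:bound}. Assume (1). Jackson \cite{Jackson} constructs a complex vector bundle over $BG$ with an effective Euler class. From any such bundle of rank $d$, Adem and Smith \cite{AS} construct a free action on a finite complex homotopy equivalent to $S^{2d-1}\times S^m$ for some $m$. Multiples of the bundle also have effective Euler classes, so $d$ can be arbitrarily large.
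\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $q>3$ be a prime, and let $F=\bZ/q\rtimes\bZ/l$, where $l$ is any divisor of $q-1$ and the action is faithful. Suppose that $F$ acts freely on a finite complex $X\simeq S^n\times S^m$ with $n,m\ge1$. We claim that $n+m\ge l/6-2$.

The action on integral cohomology factors through a finite subgroup of $GL(2,\bZ)$. So its kernel is $F_0=\bZ/q\rtimes\bZ/l_0$ with $l_0\ge l/12$. We have $H^i(F_0;\bF_q)=0$ for $0<i<2l_0-1$. If $n+m<2l_0-2$, then every class in $H^*(X;\bF_q)$ survives in the Serre spectral sequence of $X/F_0\to BF_0$. The spectral sequence would collapse, and the finite complex $X/F_0$ would have infinite-dimensional cohomology. This proves the claim.

By Theorem \ref{thm:bound}, a group which contains both $\Qd(p)$ and such an $F$ with $l>12N(p)+12$ has no free action on a finite complex homotopy equivalent to a product of two spheres. (A factor $S^0$ is excluded by Smith theory, as above.)

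The groups in (1) are of this kind. They have rank two, since $\Qd(p)$ has rank two and $l,q$ do not divide its order. For a prime $q\equiv1\pmod9$, the group $PSL(3,q)$ has rank two \cite{AS} and contains the Hessian group $\Qd(3)$ of order $216$ \cite{Mitchell}. It also contains $SO(3,q)\cong PGL(2,q)$, and hence $\bZ/q\rtimes\bZ/(q-1)$. This proves (2).
\end{proof}

We have not computed $N(p)$. For the group $\Qd(p)$ itself, Theorem \ref{thm:bound} leaves finitely many pairs $(n,m)$, and we do not decide whether any of them is realized by a free action.

\end{document}
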